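\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[The critical dimension for stable solutions]{The critical dimension for stable solutions to $(-\Delta)^m u=f(u)$ with $m\geq 3$}
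\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35J91, 35B45, 35B35, 35B08}
\keywords{polyharmonic equation, stable solution, a priori estimate, critical dimension}

\begin{abstract}
We study stable solutions of $(-\Delta)^m u=f(u)$ in dimension $N$, with $m\geq3$ and no sign, monotonicity or convexity assumption on $f$. We prove Morrey estimates independent of $f$, valid up to a Dirichlet boundary. They give $L^\infty$ bounds if $N\leq 2m+4$ and $|f(s)|\leq e^{o(s^2)}$, or if $N\geq 2m+5$ and $f$ grows below an explicit critical power. We construct entire stable solutions showing that this dimension and this power are both optimal.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the size of stable solutions of
\begin{equation}\label{eq}
(-\Delta)^m u=f(u)\quad\text{in }\Omega\subseteq\R^N,
\end{equation}
where $m\geq3$, $N>2m$ and $f\in C^1(\R)$ is arbitrary.

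\begin{defn}
{\it We call a solution $u$ of \eqref{eq} stable in $\Omega$ when
$$
\int_\Omega|\nabla^m\varphi|^2dx\geq\int_\Omega f'(u)\varphi^2dx\quad\text{for all }\varphi\in C_0^\infty(\Omega).
$$
The left-hand side equals $\int_\Omega\varphi(-\Delta)^m\varphi\,dx$.}
\end{defn}

When $m=1$, the thresholds are set by the two models $e^u$ and $|u|^{p-1}u$. Farina \cite{F1,F2} ruled out nontrivial entire stable solutions when $N\leq9$ for the first one, and below the Joseph--Lundgren exponent for the second. Brezis and V\'azquez \cite{BV} asked about regularity for general nonlinearities. Interior boundedness for $N\leq9$ was obtained by Cabr\'e and Capella \cite{CC} for radial solutions, by Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS} for $f\geq0$, and recently by Huang, Zhou and Zou \cite{HZZ} for sign-changing $f$. The optimal Morrey estimates in higher dimensions are in \cite{CFRS}.

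\medskip
When $m=2$, the two models are well understood, and there are partial results for other nonlinearities.
\begin{itemize}
\item For $e^u$, the critical dimension for the regularity of extremal solutions is $12$, see \cite{DDGM,DG}.
\item For $|u|^{p-1}u$, the sharp Liouville theorem is proved in \cite{DDWW}.
\item For positive, increasing, convex and superlinear $f$, the extremal solution of the Navier problem is bounded if $N\leq5$, and in some higher dimensions under further conditions on $f$, see \cite{CEG,A}.
\end{itemize}

When $m\geq3$, the results closest to ours again deal with explicit nonlinearities.
\begin{itemize}
\item Farina and Ferrero \cite{FF} excluded entire stable solutions for $e^u$ if $N\leq2m$.
\item Huang and Ye \cite{HY} constructed such solutions in every dimension $N>2m$. Their examples tend to $-\infty$ at a polynomial rate.
\item Luo, Wei and Zou \cite{LWZ} proved the sharp Liouville theorem for $|u|^{p-1}u$ and $m=3$. The Joseph--Lundgren exponent is then finite exactly when $N\geq15$.
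\end{itemize}

This leaves the question of what stability implies for a general $f$, and whether the two models remain the worst cases. We determine the critical dimension and the critical growth for every $m\geq3$, and they are {\it not} those of the models. Set
\begin{equation}\label{exp}
d=N-2m,\qquad \tau_*=\sqrt{\frac{N-1}{2m-1}},\qquad \g_*=\frac d2-1-\tau_*.
\end{equation}
The sign of $\g_*$ is that of $d-\frac{8m}{2m-1}$. Thus $\g_*<0$ if $N\leq2m+4$ and $\g_*>0$ if $N\geq2m+5$. In the latter case we put
$$
p_*=1+\frac{2m}{\g_*}.
$$

To treat interior and boundary estimates together, let $\Omega$ be a smooth domain, possibly $\R^N$. We consider $u\in C^{2m}(\overline\Omega\cap B_1)$ such that
\begin{equation}\label{loc}
\begin{cases}
u\text{ is a stable solution of \eqref{eq} in }\Omega\cap B_1,\\
u=|\nabla u|=\dots=|\nabla^{m-1}u|=0\ \text{ on }\partial\Omega\cap B_1,\\
\|u\|_{H^m(\Omega\cap B_1)}\leq\Lambda,
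\end{cases}
\end{equation}
and we extend $u$ by zero to $B_1$. Let $u_{y,r}$ be the mean of $u$ on $B_r(y)$, and
$$
\Theta(y,r)=\sum_{k=1}^m r^{2k-N}\int_{B_r(y)}|\nabla^ku|^2dx.
$$

\begin{thm}\label{thm1}
Let $m\geq3$, $N>2m$, $f\in C^1(\R)$, and let $u$ satisfy \eqref{loc}. Let $y\in\overline\Omega\cap B_{3/4}$ and $0<r\leq\frac18$.
\begin{itemize}
\item[(i)] For every $\g>\max(\g_*,0)$,
$$
r^{-N}\int_{B_r(y)}u^2dx+\Theta(y,r)\leq C\Lambda^2r^{-2\g}.
$$
\item[(ii)] If $N\leq2m+4$ and $B_{2r}(y)\subset\Omega$, then
$$
\Theta(y,r)\leq C\Lambda^2\quad\text{and}\quad |u_{y,r}|\leq C\Lambda|\ln r|^{1/2}.
$$
\end{itemize}
The constants depend only on $m$, $N$, $\Omega$ and, in {\rm(i)}, on $\g$. They do not depend on $f$.
\end{thm}

The bound on the means in (ii) is the one enjoyed by $H^m$ functions in the conformal dimension $2m$. In this sense stability gains four dimensions.

\begin{thm}\label{thm2}
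Let $m\geq3$, $N>2m$ and let $u$ satisfy \eqref{loc}. Suppose that $|f(s)|\leq\Phi(|s|)$, where $\Phi\geq1$ is nondecreasing and one of the following holds:
\begin{itemize}
\item[(i)] $N\leq2m+4$ and $\ln\Phi(s)=o(s^2)$ as $s\to\infty$;
\item[(ii)] $N\geq2m+5$ and $\Phi(s)=O(s^p)$ as $s\to\infty$, for some $1<p<p_*$.
\end{itemize}
Then $\|u\|_{L^\infty(B_{1/2})}\leq C(m,N,\Omega,\Phi,\Lambda)$.
\end{thm}

None of the numbers $2m+4$, $\g_*$ and $p_*$ can be improved. This follows by rescaling the entire solutions of the next theorem, which also yields unbounded stable solutions in $H^m_{\rm loc}$; see Corollary \ref{sharp}.

\begin{thm}\label{thm3}
Let $m\geq3$ and $N\geq2m+5$.
\begin{itemize}
\item[(i)] There is a bounded $g\in C^\infty(\R)$ such that $(-\Delta)^mu=g(u)e^u$ has a smooth radial solution which is stable in $\R^N$ and equals $-2m\ln|x|+\chi(\ln|x|)$ for large $|x|$.
\item[(ii)] For every $p>p_*$, there is a bounded $g\in C^\infty(\R)$ such that $(-\Delta)^mu=g(\ln u)u^p$ has a smooth positive radial solution which is stable in $\R^N$ and equals $|x|^{-\frac{2m}{p-1}}\chi(\ln|x|)$ for large $|x|$.
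\end{itemize}
In both cases $\chi$ is periodic, and $g$ is periodic near $-\infty$.
\end{thm}

For $m=3$, a periodic factor in front of $e^u$ therefore produces a singular stable solution in $\R^{11}$, while the explicit singular solution for $e^u$ is stable only when $N\geq15$. For all $m\geq3$, $p_*$ lies strictly below the Joseph--Lundgren exponent, see Remark \ref{JL}. Our thresholds coincide instead with those of the $q$-Laplacian for $q=2m$, namely the condition $N<q+\frac{4q}{q-1}$ and the Morrey exponent $2+2\sqrt{(N-1)/(q-1)}$ of \cite{CCS,CMS}.

\medskip
We leave open the case $p=p_*$. We also do not know whether the growth condition in Theorem \ref{thm2}(i) can be removed, although it can for radial solutions (Remark \ref{radial}). The functions $g$ that we construct change sign, so optimality refers to the class of all nonlinearities with the given growth.

\medskip
The estimates use the test function $|x|^{-\sigma}x\cdot\nabla u$ of \cite{CC,CFRS}. For $m\geq3$ it leads to a quadratic form of order $2m$ with no evident sign, and the main point is to prove its coercivity in the whole range $\g>\max(\g_*,0)$ that we need (Lemma \ref{symbol}). As in the study of Rellich inequalities \cite{CM,FF}, we work in the variable $t=\ln r$. If $Y$ is a spherical harmonic of degree $\ell$ and $z\in\mathbb C$, then
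\begin{equation}\label{P}
(-\Delta)^m(r^{-z}Y)=P_\ell(z)r^{-z-2m}Y,\qquad P_\ell(z)=\prod_{j=0}^{m-1}(z+\ell+2j)(d+\ell+2j-z).
\end{equation}
For $\xi\in\R$, set
$$
a_j=\frac d2+\ell+2j,\qquad H_\ell(\xi)=P_\ell\Big(\frac d2+i\xi\Big)=\prod_{j=0}^{m-1}(a_j^2+\xi^2).
$$
Expand $\varphi=r^{-d/2}\sum_Y\phi_Y(\ln r)Y$ in an orthonormal basis of spherical harmonics, and write $\phi_Y(t)=(2\pi)^{-1/2}\int\hat\phi_Y(\xi)e^{-i\xi t}d\xi$. Plancherel's formula gives
\begin{equation}\label{planch}
\int_{\R^N}|\nabla^m\varphi|^2dx=\sum_Y\int_\R H_\ell(\xi)|\hat\phi_Y(\xi)|^2d\xi.
\end{equation}

\section{A priori estimates}

This section contains the proofs of Theorems \ref{thm1} and \ref{thm2}. Both rest on the following inequality.

\begin{lem}\label{symbol}
Let $\max(\g_*,0)<\g\leq\frac d2-1$, $z=\g+i\xi$ and $\lambda=1+\ell+|\xi|$. Then for all $\ell\geq0$ and $\xi\in\R$,
$$
S_\ell(\xi):=\re\big[\bar z(z+2m)P_\ell(z)\big]-|z|^2H_\ell(\xi)\geq c\big(|z|^2\lambda^{2m-2}+\g\ell^4\lambda^{2m-4}\big),
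$$
where $c>0$ depends only on $m$, $N$ and a positive lower bound for $\g-\g_*$.
\end{lem}

\begin{proof}
By symmetry and continuity, we may take $\xi>0$. Put
$$
\tau=\frac d2-1-\g\in[0,\tau_*),\qquad \delta=d-(2m-1)(\tau^2-1)_+.
$$
Since $\tau_*^2=1+\frac d{2m-1}$, we have $\delta>0$. Let $w_j=a_j+i\xi$ for $0\leq j\leq m$, $A=|w_0|^2$, $k=2m\ell$, and
$$
G(s)=\frac1{H_\ell(\xi)}\prod_{j=0}^{m-1}\big[(a_j+1)^2+(\xi+is)^2\big],\quad s\in\R.
$$

{\it Step 1.} We show that
\begin{equation}\label{G}
\im G(\tau)\geq0,\qquad \re G(\tau)\geq1+\frac{k+m\delta}{A}.
\end{equation}
Up to a positive constant, $G$ is the product of the $2m$ factors $\xi+i(s\pm(a_j+1))$. Its argument therefore increases strictly from $0$ to $m\pi$ as $s$ runs over $[0,\infty)$. Hence $\re G$, which is an even polynomial of degree $2m$, has $m$ positive zeros $s_1<\dots<s_m$, and
$$
\re G(s)=G(0)\prod_{j=1}^m\Big(1-\frac{s^2}{s_j^2}\Big).
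$$
On $[0,s_1]$ this is a decreasing and convex function of $s^2$, and $\im G\geq0$ there.

At $s=1$ the $j$-th factor of $G$ is $w_j\bar w_{j+1}$, so the product telescopes:
$$
G(1)=\frac{\bar w_m}{\bar w_0}=1+\frac{2mw_0}{A},\qquad \frac{G'(1)}{G(1)}=\sum_{j=0}^{m-1}\Big(\frac1{\bar w_{j+1}}-\frac1{w_j}\Big).
$$
The argument of $G$ at $s=1$ is $\arg w_0-\arg w_m<\frac\pi2$, thus $s_1>1$. Moreover,
\begin{align*}
-\re G'(1)&=\re\Big[\frac{\bar w_m}{\bar w_0}\Big(\frac1{w_0}-\frac1{\bar w_m}-\sum_{j=1}^{m-1}\frac{2i\xi}{|w_j|^2}\Big)\Big]\\
&=\frac{2m}A\Big(1+2\sum_{j=1}^{m-1}\frac{\xi^2}{|w_j|^2}\Big)\leq\frac{2m(2m-1)}A.
\end{align*}
Using monotonicity for $s\leq1$ and convexity in $s^2$ for $s\geq1$, we find
$$
\re G(s)\geq1+\frac mA\big[d+2\ell-(2m-1)(s^2-1)_+\big]\quad\text{on }[0,s_1].
$$
The right-hand side is at least $1$ for $s\leq\tau_*$. Hence $s_1>\tau_*$, and \eqref{G} follows.

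\medskip
{\it Step 2.} We have $(a_j+1)^2+(\xi+i\tau)^2=(z+\ell+2j+2)(d+\ell+2j-z)$. By \eqref{P},
\begin{equation}\label{kappa}
S_\ell(\xi)=|z|^2H_\ell(\xi)\big[\re(\kappa G(\tau))-1\big],
\end{equation}
where
$$
\kappa=\frac{(z+2m)(z+\ell)}{z(z+\ell+2m)}=1+\frac{k}{z(z+\ell+2m)}.
$$
Let $A_1=|z+\ell+2m|^2\geq4k$ and $b=\g(2\g+\ell+2m)$. Then
$$
\im\kappa\leq0,\qquad\re\kappa=1-\frac k{A_1}+\frac{kb}{A_1|z|^2}\geq\frac34.
$$
In view of \eqref{G}, $\re(\kappa G(\tau))\geq\re\kappa\,\re G(\tau)$, and so
\begin{align*}
\re(\kappa G(\tau))-1&\geq\frac{3m\delta}{4A}+\frac k{AA_1}\Big[A_1-A-k+\frac{(A+k)b}{|z|^2}\Big]\\
&\geq\frac{3m\delta}{4A}+\frac k{AA_1}\Big[\Gamma+\frac{\g\ell^3}{|z|^2}\Big],\qquad\Gamma:=A_1-A-k+b.
\end{align*}
In the last line we used $A\geq|z|^2+\ell^2$ and $b\geq\g\ell$. As $A$, $A_1$ and $H_\ell^{1/m}$ are comparable to $\lambda^2$, it remains to check that $\Gamma\geq0$. With $\sigma=\tau+1=\frac d2-\g$,
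$$
\Gamma=\ell(2m-2\sigma+\g)+4m^2-\sigma^2+2\g(3m-\sigma+\g).
$$
This is nonnegative if $\sigma\leq m$. If $\sigma>m\geq3$, then $\delta>0$ reads $2\g+2\sigma>(2m-1)\sigma(\sigma-2)$, whence
$$
2\g>\sigma(5\sigma-12)\geq\max(3\sigma,15\sigma-36).
$$
It follows that $\g\geq2\sigma-2m$ and $2\g(\g-\sigma)\geq\sigma^2$, so again $\Gamma\geq0$.
\end{proof}

Next we eliminate $f$ from the stability inequality.

\begin{lem}\label{inner}
To each smooth vector field $X$ one can associate a quadratic form
$$
\cB_X(v)=\sum_{1\leq|\alpha|,|\beta|\leq m}\int b_{\alpha\beta}\,\partial^\alpha v\,\partial^\beta v\,dx,
$$
where $b_{\alpha\beta}$ is a universal linear combination of products $\partial^\mu X_i\,\partial^\nu X_j$ with $|\mu|+|\nu|=2m+2-|\alpha|-|\beta|$, so that the following holds. If $D=X\cdot\nabla$ and $v\in C_0^\infty$, then
\begin{equation}\label{BX}
\cB_X(v)=\int|\nabla^mDv|^2dx-\int Dv\;D(-\Delta)^mv\,dx.
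\end{equation}
If $X$ has compact support in $B_1$ and is tangent to $\partial\Omega$, then $\cB_X(u)\geq0$ for every $u$ satisfying \eqref{loc}.
\end{lem}

\begin{proof}
Let $F(v,w)=\sum\int a_{\alpha\beta}\partial^\alpha v\,\partial^\beta w$, the sum being over $1\leq|\alpha|,|\beta|\leq m$. Then
$$
(\delta_XF)(v,w):=F(Dv,w)+F(v,Dw)
$$
is a form of the same type. Indeed, the terms in which $X$ is not differentiated add up to $a_{\alpha\beta}D(\partial^\alpha v\,\partial^\beta w)$, and we integrate them by parts. Let $E(v,w)=\int\nabla^mv\cdot\nabla^mw$ and $X'=(\operatorname{div}X)X$. The right-hand side of \eqref{BX} equals
$$
E(Dv,Dv)+E(v,D^2v+X'\cdot\nabla v)=\tfrac12(\delta_X^2E+\delta_{X'}E)(v,v),
$$
and we take this as the definition of $\cB_X(v)$.

If $X$ is tangent to $\partial\Omega$ and compactly supported in $B_1$, then $Du$, $D^2u$ and $X'\cdot\nabla u$ belong to $H_0^m(\Omega\cap B_1)$. The same computation on $\Omega$ produces no boundary term, so \eqref{BX} holds for $u$ with integrals over $\Omega$. Since $D(-\Delta)^mu=f'(u)Du$, stability gives $\cB_X(u)\geq0$.
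\end{proof}

We will estimate the weighted integrals
\begin{align*}
\cA_\g(v;y,\rho)&=\sum_{k=0}^m\int_{B_\rho(y)}|x-y|^{2\g+2k-N}|\nabla^kv|^2dx,\\
\cR_\g(v;y,\rho)&=\sum_{k=0}^{m-1}\int_{B_\rho(y)}|x-y|^{2\g+2k-N}\big|\nabla^k\big((x-y)\cdot\nabla v\big)\big|^2dx.
\end{align*}
When $y=0$ and $\rho=\infty$, we write $\cA_\g(v)$ and $\cR_\g(v)$.

\begin{prop}\label{center}
Let $u$ satisfy \eqref{loc} and let $\max(\g_*,0)<\g\leq\frac d2-1$. There is $\rho_0\in(0,\frac1{16})$, depending only on $\Omega$, such that
\begin{align}
\cA_\g(u-u_{y,\rho};y,\rho/2)&\leq C\rho^{2\g}\Theta(y,\rho)&&\text{if }B_\rho(y)\subset\Omega\cap B_1,\label{int}\\
\cA_\g(u;y,\rho_0)&\leq C\Lambda^2&&\text{if }y\in\partial\Omega\cap B_{7/8}.\label{bdy}
\end{align}
If $d=4$, both estimates also hold for $\g=0$, with $\cR_0$ in place of $\cA_0$.
\end{prop}

\begin{proof}
Let $\sigma=\frac d2-\g$ and $X_0=|x|^{-\sigma}x$. Take $v\in C_0^\infty(\R^N\setminus\{0\})$ and expand it as $v=r^{-\g}\sum_Y\phi_Y(\ln r)Y$. The operator $X_0\cdot\nabla$ maps $r^{-z}Y$ to $-zr^{-z-\sigma}Y$. Thus \eqref{P}, \eqref{planch} and \eqref{BX} give
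$$
-\cB_{X_0}(v)=\sum_Y\int_\R S_\ell(\xi)|\hat\phi_Y(\xi)|^2d\xi.
$$
Now $\cA_\g(v)$ and $\cR_\g(v)$ are comparable to the squared norms of $e^{\g t}v$ in $H^m(\R\times\mathbb S^{N-1})$ and of $e^{\g t}\partial_tv$ in $H^{m-1}(\R\times\mathbb S^{N-1})$. These correspond to the multipliers $\lambda^{2m}$ and $|z|^2\lambda^{2m-2}$. By Lemma \ref{symbol},
\begin{equation}\label{coer}
-\cB_{X_0}(v)\geq c\,\cR_\g(v)+c_\g\cA_\g(v),\qquad c,\,c_\g>0,
\end{equation}
where $c$ stays bounded below as $\g\to0$ if $d=4$. The coefficient $b_{\alpha\beta}$ of $\cB_{X_0}$ is homogeneous of degree $2\g+|\alpha|+|\beta|-N$. By density, \eqref{coer} extends to all $v$ with $\cA_\g(v)<\infty$.

To prove \eqref{bdy}, choose coordinates centered at $y$ such that $\partial\Omega=\{x_N=h(x')\}$ in $B_{2\rho_0}$, with $h(0)=0$ and $\nabla h(0)=0$. The field
$$
Z=x+\big(x'\cdot\nabla h(x')-h(x')\big)e_N=x+O(|x|^2)
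$$
is tangent to $\partial\Omega$. Fix $\zeta\in C_0^\infty(B_{2\rho_0})$ equal to $1$ on $B_{\rho_0}$, and set $X=\zeta|x|^{-\sigma}Z$, $v=\zeta u$. Since $v\in W^{m,\infty}$ and $\g>0$, $\cA_\g(v)$ is finite. Apply Lemma \ref{inner} to $(1-\zeta(x/\e))X$. The coefficients are $O(|x|^{2\g+2-N})$ uniformly in $\e$, so dominated convergence gives $\cB_X(u)\geq0$. In $B_{\rho_0}$ we have $\nabla^k(X-X_0)=O(|x|^{2-\sigma-k})$ for all $k$. Therefore
$$
0\leq\cB_X(u)\leq\cB_{X_0}(v)+C\Lambda^2+C\cA_{\g+1/2}(v),
$$
and \eqref{coer} yields
\begin{equation}\label{absorb}
c\,\cR_\g(v)+c_\g\cA_\g(v)\leq C\Lambda^2+C\cA_{\g+1/2}(v).
\end{equation}
Splitting the integral at $|x|=\e$, we get $\cA_{\g+1/2}(v)\leq\e\cA_\g(v)+C_\e\Lambda^2$. This proves \eqref{bdy}. If $d=4$, the constant $C$ in \eqref{absorb} is uniform for $0<\g\leq1$, and $\cA_{\g+1/2}(v)\leq\cA_{1/2}(v)\leq C\Lambda^2$. Letting $\g\to0$ gives $\cR_0(v)\leq C\Lambda^2$.

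For \eqref{int}, rescale $B_\rho(y)$ to $B_1$ and subtract the mean of $u$. This changes $f$ but preserves stability. The same argument with $Z=x$, followed by Poincar\'e's inequality, finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We may assume $d\geq4$. Indeed, if $d<4$, then $u$ is also a stable solution as a function of $2m+4$ variables, and $\Omega$ is replaced by $\Omega\times\R^{4-d}$. The argument below works with any radius less than $1$ instead of $\frac34$, so its conclusions pass to $\R^N$ by Fubini's theorem, a covering, and Poincar\'e's inequality for the means.

Let $\rho=\operatorname{dist}(y,\partial\Omega)$. When $\rho$ is small, let $\bar y\in\partial\Omega$ be a nearest point to $y$. All the estimates are trivial for $r$ bounded away from $0$.

\medskip
{\it Proof of} (i). Decreasing $\g$, we may suppose $\g\leq\frac d2-1$. If $\rho\geq\rho_0/4$, apply \eqref{int} in $B_{\rho_0/4}(y)$. Otherwise \eqref{bdy} at $\bar y$ gives (i) for $r\geq\rho/2$, because $B_r(y)\subset B_{3r}(\bar y)$. In particular $\rho^{2\g}(u_{y,\rho}^2+\Theta(y,\rho))\leq C\Lambda^2$ if $\rho>0$, and \eqref{int} covers $r<\rho/2$.

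\medskip
{\it Proof of} (ii). Here $d=4$. As in \cite{CFRS}, we recover the full gradient by moving the center. Suppose that points $y_1,\dots,y_N$ satisfy
$$
C^{-1}r\leq|x-y_i|\leq4r,\quad|\det(x-y_1,\dots,x-y_N)|\geq C^{-1}r^N\quad\text{for all }x\in B_r(y).
$$
Solving for $\nabla u$ in terms of the functions $(x-y_i)\cdot\nabla u$ and differentiating, we obtain
\begin{equation}\label{multi}
\Theta(y,r)\leq C\sum_{i=1}^N\cR_0(u;y_i,4r).
\end{equation}

Fix a small $\rho_1>0$ depending on $\Omega$. If $\rho<\rho_1$, choose coordinates with $\bar y=0$ and $y=\rho e_N$. Let $y_N=0$ and, for $i<N$, let $y_i$ be the point of $\partial\Omega$ lying over $\rho e_i$. Then \eqref{multi} and Proposition \ref{center} give $\Theta(y,\rho/2)\leq C\Lambda^2$. If $\rho\geq\rho_1$, we replace $\rho$ by $\rho_1$, and this bound is trivial. In both cases, the interior part of Proposition \ref{center} implies
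$$
\cR_0(u;y',\rho/8)\leq C\Lambda^2\quad\text{for all }y'\in B_{\rho/4}(y).
$$
For $r\leq\rho/32$, use \eqref{multi} with $y_N=y-2re_N$ and $y_i=y_N+2re_i$, $i<N$. We conclude that $\Theta(y,r)\leq C\Lambda^2$ for all $r\leq\rho/2$.

Finally, given a point $y'$ and a ball $B\subset B_2$, let $a(s)$ be the mean of $u$ on $y'+sB$. Then $sa'(s)$ is the mean of $(x-y')\cdot\nabla u$ on the same ball. By Fubini's theorem, $\int_0^{s_0}|sa'(s)|^2\frac{ds}s\leq C\cR_0(u;y',2s_0)$, and so
$$
|a(s)-a(s_0)|^2\leq C\cR_0(u;y',2s_0)\ln\frac{s_0}s\quad\text{for }s<s_0.
$$
If $\rho<\rho_1$, take $y'=\bar y$, $B=B_{1/2}(e_N)$ and $s_0=\rho_1$. This gives $|u_{y,\rho/2}|\leq C\Lambda|\ln\rho|^{1/2}$, which is trivially true also for $\rho=\rho_1$. The bound on $\Theta$ extends it to radii in $[\rho/16,\rho/2]$. For smaller radii, take $y'=y$, $B=B_1$ and $s_0=\rho/16$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
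The local $L^q$ estimates for the Dirichlet problem \cite{ADN} and the Sobolev embedding give, for $y\in\overline\Omega\cap B_{3/4}$ and $r\leq\frac18$,
\begin{equation}\label{adn}
|u(y)|+r|\nabla u(y)|\leq C\Big(r^{-N}\int_{B_r(y)}u^2dx\Big)^{1/2}+Cr^{2m}\sup_{\Omega\cap B_r(y)}|f(u)|.
\end{equation}
Let $M(s)=\sup_{B_s}|u|$. Fix $\frac12\leq s<s'\leq\frac58$, and write $\e=s'-s$, $M=M(s')$. Below, $C'$ may depend also on $\Phi$ and $\Lambda$.

\smallskip
{\it Case 1: $N\leq2m+4$.} We use logarithmic interpolation, as in \cite{BG}. By \eqref{adn}, $|\nabla u|\leq M_1:=C(M/\e+\Phi(M))$ in $B_{s+\e/2}$. Let $r=\e/(4+M_1)$ and $y\in B_s$. If $B_{2r}(y)\subset\Omega$, then $|u(y)|\leq|u_{y,r}|+1$. Otherwise $u$ vanishes somewhere in $B_{2r}(y)$, and $|u(y)|\leq1$. Theorem \ref{thm1}(ii) and $\ln\Phi(M)=o(M^2)$ imply
$$
M(s)\leq1+C\Lambda|\ln r|^{1/2}\leq\tfrac12M+C'\e^{-1}.
$$

{\it Case 2: $N\geq2m+5$.} Choose $\g_*<\g<\frac{2m}{p-1}$ and $r=\min\big(\e,c(1+M)^{-\frac{p-1}{2m}}\big)$ with $c>0$ small. By \eqref{adn}, Theorem \ref{thm1}(i) and Young's inequality,
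$$
M(s)\leq C\Lambda r^{-\g}+\tfrac14(1+M)\leq\tfrac12M+C'\e^{-\g}.
$$

In both cases, iterating along $s_k=\frac58-\frac18\theta^k$, with $\theta<1$ close to $1$, gives $M(\frac12)\leq C'$.
\end{proof}

We record two consequences. The first is a Liouville theorem. The second gives classical solvability beyond the Sobolev exponent; see \cite{GGS} for background on this problem.

\begin{cor}\label{liou}
Let $m\geq3$, $N>2m$ and $f\in C^1(\R)$.
\begin{itemize}
\item[(i)] Let $u$ be a stable solution in $\R^N$. If $\liminf_{R\to\infty}R^{2\g}\Theta(0,R)=0$ for some $\g\geq0$ with $\g>\g_*$, then $u$ is constant.
\item[(ii)] Let $\Omega$ be smooth and bounded, and let $f$ be as in Theorem \ref{thm2}. Suppose that $F(s)=\int_0^sf\leq\frac\mu2s^2+C$, with $\mu\geq0$ below the first Dirichlet eigenvalue of $(-\Delta)^m$. Then \eqref{eq} has a stable solution in $C^{2m}(\overline\Omega)\cap H_0^m(\Omega)$.
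\end{itemize}
\end{cor}

\begin{proof}
For (i), we may again assume $d\geq4$ and $\g\leq\frac d2-1$. Let $\rho=R\to\infty$ in the scale invariant estimate \eqref{int}. We get $\nabla u=0$ if $\g>0$, and $x\cdot\nabla u=0$ if $\g=0$. Either way $u$ is constant.

For (ii), let $F_k(s)=\zeta(s/k)F(s)$, where $0\leq\zeta\leq1$ is a cutoff equal to $1$ near $0$. Then $|F_k'(s)|\leq C\Phi(|s|)$. The minimizers of $\int\frac12|\nabla^mv|^2-F_k(v)$ in $H^m_0(\Omega)$ are classical, stable and bounded in $H^m$. By Theorem \ref{thm2} they are uniformly bounded, so they solve \eqref{eq} for large $k$.
\end{proof}

\begin{rem}\label{radial}
Let $N\leq2m+4$ and let $u$ be a radial stable solution in $B_1$. Only $\ell=0$ occurs, and then $\kappa=1$ in \eqref{kappa}. Since $\re G$ is even, $S_0\geq c|z|^2\lambda^{2m-2}$ whenever $|\tau|<\tau_*$, in particular for $\max(\g_*,-1)<\g<0$. Applying this to $v-v(0)$ in the proof of \eqref{int}, we get $\cR_\g(u;0,\frac12)\leq C\Lambda^2$. Hence $|\nabla u|\leq C\Lambda|x|^{-\g-1}$ in $B_{1/2}$, and $u$ satisfies a H\"older estimate with no condition on $f$.
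\end{rem}

\section{Oscillating stable solutions}

We turn to Theorem \ref{thm3}. We first build a model made of thin spherical shells, clamped to one another, whose stability reduces to a first order Hardy inequality. We then show that clamping can be enforced by a smooth nonlinearity. Where the profile takes each value only once, $f$ is simply read off from the profile, as in \cite{V}.

Fix $0\leq\g<\g_*$ and put
$$
\tau=\frac d2-1-\g>\tau_*>1.
$$
Radial functions are regarded as functions of $t=\ln r$. Equation \eqref{eq} becomes
\begin{equation}\label{ode}
\cP u=e^{2mt}f(u),\qquad\cP=P_0(-\partial_t)=(-1)^m\partial_t^{2m}+\cdots.
\end{equation}
Write $H_\ell(\xi)=\sum_{i=0}^me_{\ell,i}\xi^{2i}$, and set
$$
\cL_\ell=H_\ell(i\partial_t),\qquad\cE_\ell(\phi;I)=\sum_{i=0}^me_{\ell,i}\int_I|\phi^{(i)}|^2dt.
$$
All the $e_{\ell,i}$ are positive, and
\begin{equation}\label{ecoef}
e_{\ell,m}=1,\qquad e_{1,m-1}-e_{0,m-1}=\sum_{j=0}^{m-1}(d+4j+1)=m(N-1).
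\end{equation}
Differentiating \eqref{eq} with respect to $x_1$ shows that
\begin{equation}\label{jac}
\cL_1W=VW,\quad\text{where }W=-e^{(d/2-1)t}u',\quad V=e^{2mt}f'(u).
\end{equation}
Since $P_0(0)=0$, the equation $\cP u=0$ is equivalent to an equation $\cM W=0$ of order $2m-1$ with constant coefficients, which implies $\cL_1W=0$. Finally $H_\ell\geq H_0$, so by \eqref{planch} a radial solution is stable in $\R^N$ as soon as
\begin{equation}\label{goal}
\cE_0(\phi;\R)\geq\int_\R V\phi^2dt\quad\text{for all }\phi\in H^m(\R).
\end{equation}

\medskip
{\it The model.} Let $h>0$ be small. Define nodes $0=t_0<t_1<\cdots$ so that $I_j=(t_j,t_{j+1})$ has length $h/4$ for even $j$ and $h$ for odd $j$. Put $I_{-1}=(-\infty,0)$ and $T=5h/4$. We say that a function is {\it pinned} if its derivatives of order $0,\dots,m-2$ vanish at every node.

For small $k>0$, let $\omega_k$ be the function such that $t\mapsto\omega_k(t/k)$ lies in the kernel of $\cM$ and
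$$
\omega_k^{(i)}(0)=\omega_k^{(i)}(1)=0\ \text{ for }i\leq m-2,\qquad\omega_k^{(m-1)}(0)=1.
$$
At $k=0$ the rescaled problem is Hermite interpolation by polynomials of degree at most $2m-2$. So $\omega_k$ exists and converges in $C^\infty([0,1])$, as $k\to0$, to
$$
\omega(y)=\frac{y^{m-1}(1-y)^{m-1}}{(m-1)!}.
$$
By Rodrigues' formula, $\omega^{(m-1)}$ is the Legendre polynomial of degree $m-1$ in $1-2y$. Hence
\begin{equation}\label{leg}
\omega^{(m-1)}(1)=(-1)^{m-1},\qquad\int_0^1|\omega^{(m-1)}|^2dy=\frac1{2m-1}.
\end{equation}
On $I_j$, $j\geq0$, define
$$
W_0(t)=e^{\tau t_j}k^{m-1}\alpha_j(y)\omega_k(y),\qquad k=|I_j|,\quad y=\frac{t-t_j}k.
$$
Here $\alpha_j=(-1)^{m-1}$ for even $j$. For odd $j$, $\alpha_j$ is constant on $[0,\frac13]$ and on $[\frac23,1]$, and interpolates in between by means of a fixed cutoff. The two constants are chosen to make $W_0^{(m-1)}$ continuous. They do not depend on $j$ and tend to $1$ as $h\to0$.

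On $I_{-1}$ we start from
$$
W_*(t)=\frac{e^{(d/2+1)t}}{(m-1)!}\Big(\frac{1-e^{2t}}2\Big)^{m-1},
$$
which satisfies $\cL_1W_*=0$ and $\cL_0(e^{-t}W_*)=0$. Let $\widetilde W$ solve $\cM\widetilde W=0$ with $\widetilde W-W_*=O(t^{2m-1})$ at $0$. Set
$$
W_0=W_*+\zeta(t/h)(\widetilde W-W_*)\quad\text{on }I_{-1},
$$
where $\zeta$ is a fixed cutoff equal to $1$ on $[-1,0]$ and to $0$ on $(-\infty,-2]$.

The function $W_0$ is $C^{m-1}$, piecewise smooth and pinned, and it vanishes only at the nodes. It satisfies $W_0(t+T)=e^{\tau T}W_0(t)$ for $t\geq0$. In the sense of distributions,
$$
\cL_1W_0=V_0W_0+\sum_{j\geq0}\mu_j,
$$
where $\mu_j\in H^{-m}$ is supported at $t_j$, and $V_0$ is smooth, bounded, zero near the nodes and $T$-periodic for $t>0$. On $I_{-1}$, $V_0$ is supported in $[-2h,-h]$, where it is $O(h^{-m})$. On $(0,\infty)$, it is supported in the middle thirds of the long intervals, where it is $o(h^{-2m})$ because $\omega^{(2m)}=0$.

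For $\phi\in H^m(\R)$, let
$$
\beta_j=\frac{\phi^{(m-1)}(t_j)}{W_0^{(m-1)}(t_j)},\qquad
Q(\phi)=\cE_0(\phi;\R)-\int_\R V_0\phi^2dt-\sum_{j\geq0}\big\langle\mu_j,\,2\beta_j\phi-\beta_j^2W_0\big\rangle.
$$
By periodicity, $Q$ is a bounded quadratic form on $H^m(\R)$.

\begin{lem}\label{model}
If $h$ is small enough, there are $c,K>0$ such that
$$
Q(\phi)+K\sum_{j\geq0}\sum_{i=0}^{m-2}|\phi^{(i)}(t_j)|^2\geq c\|\phi\|_{H^m(\R)}^2\quad\text{for all }\phi\in H^m(\R).
$$
\end{lem}

\begin{proof}
For fixed $h$, the double sum controls the squared distance from $\phi$ to the pinned functions. It is therefore enough to prove that $Q$ is coercive on these. Let $\phi$ be pinned. For any pinned $\eta$, integration by parts gives
$$
\langle\mu_j,\eta\rangle=\big(W_0^{(m)}(t_j^-)-W_0^{(m)}(t_j^+)\big)\eta^{(m-1)}(t_j).
$$
Consequently $Q(\phi)=\sum_{j\geq-1}q_{0,j}(\phi)$, where
$$
q_{\ell,j}(\phi)=\cE_\ell(\phi;I_j)-\int_{I_j}V_0\phi^2dt-\bigg[\frac{W_0^{(m)}}{W_0^{(m-1)}}\,|\phi^{(m-1)}|^2\bigg]_{t_j^+}^{t_{j+1}^-},
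$$
with no term at $-\infty$ when $j=-1$. Let $\beta$ be the piecewise affine function on $[0,\infty)$ with $\beta(t_j)=\beta_j$. Decompose
$$
\phi=\beta W_0+\psi\ \text{ on }(0,\infty),\qquad\phi=\beta_0e^{-t}W_*+\psi\ \text{ on }I_{-1}.
$$
Then $\psi\in H_0^m(I_j)$ for all $j\geq-1$. For fixed $h$, $\|\phi\|^2_{H^m(\R)}$ is comparable to
$$
\cN=\beta_0^2+\cE_0(\psi;I_{-1})+\int_0^\infty\big[e^{2\tau t}(\beta'^2+\beta^2)+|\psi^{(m)}|^2\big]dt.
$$
In this proof, $o(1)$ refers to $h\to0$ and is uniform in $j$ and $\phi$.

\smallskip
{\it The thin intervals.} Let $j\geq0$. Since $\cL_1W_0=V_0W_0$ in $I_j$, the function $W_0$ is in the kernel of $q_{1,j}$ on pinned functions. So $q_{1,j}(\phi)=q_{1,j}(\phi-\beta_jW_0)$. Rescale functions on $I_j$ as $e^{\tau t_j}k^{m-1}\eta(y)$. Then the form $ke^{-2\tau t_j}q_{1,j}$ converges in norm on $H^m(0,1)$ to
$$
q(\eta)=\int_0^1|\eta^{(m)}|^2dy-\bigg[\frac{\omega^{(m)}}{\omega^{(m-1)}}\,|\eta^{(m-1)}|^2\bigg]_0^1.
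$$
The polynomial $y\omega$ has degree $2m-1$, so its $m$-th derivative is orthogonal to $\eta^{(m)}$ for all $\eta\in H_0^m(0,1)$. Integrating by parts,
$$
\int_0^1|(y\omega)^{(m)}|^2dy=\big(\omega^{(m)}(1)+m\omega^{(m-1)}(1)\big)\omega^{(m-1)}(1).
$$
Hence $q(sy\omega+\eta)=ms^2+\int_0^1|\eta^{(m)}|^2$ for $s\in\R$ and $\eta\in H_0^m(0,1)$. With $s=\beta_{j+1}-\beta_j$, this yields
$$
q_{1,j}(\phi)=(1+o(1))D_j,\qquad D_j=\int_{I_j}\big(me^{2\tau t}\beta'^2+|\psi^{(m)}|^2\big)dt.
$$
Also $\int_{I_j}|(\phi-\beta_jW_0)^{(m-1)}|^2\leq Ch^2D_j$. By \eqref{ecoef}, Poincar\'e's inequality and \eqref{leg},
\begin{align*}
q_{1,j}(\phi)-q_{0,j}(\phi)&=\big(m(N-1)+o(1)\big)\int_{I_j}|\phi^{(m-1)}|^2dt\\
&\leq\big(m\tau_*^2+o(1)\big)\int_{I_j}e^{2\tau t}\beta^2dt+o(1)D_j.
\end{align*}

{\it The interval $I_{-1}$.} As $\cL_0(e^{-t}W_*)=0$, we have
$$
\cE_0(\phi;I_{-1})=\cE_0(\psi;I_{-1})+\beta_0^2\big(W_*^{(m)}(0)-mW_*^{(m-1)}(0)\big)W_*^{(m-1)}(0).
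$$
Moreover $\phi^2\leq C|t|^{2m-2}\cN$ on $I_{-1}$, so that $\int_{I_{-1}}|V_0|\phi^2\leq Ch^{m-1}\cN$. Therefore
$$
q_{0,-1}(\phi)\geq\cE_0(\psi;I_{-1})-m\beta_0^2-o(1)\cN.
$$

Adding up, we obtain
$$
Q(\phi)\geq m\int_0^\infty e^{2\tau t}(\beta'^2-\tau_*^2\beta^2)dt-m\beta_0^2+\cE_0(\psi;I_{-1})+\int_0^\infty|\psi^{(m)}|^2dt-o(1)\cN.
$$
Expanding $\int_0^\infty e^{2\tau t}(\beta'+\tau\beta)^2\geq0$ gives the Hardy inequality
$$
\int_0^\infty e^{2\tau t}\beta'^2dt\geq\tau^2\int_0^\infty e^{2\tau t}\beta^2dt+\tau\beta_0^2.
$$
Since $\tau>\tau_*>1$, we conclude that $Q(\phi)\geq c\,\cN$ for small $h$.
\end{proof}

To replace the nodes by a smooth nonlinearity, we need an algebraic fact.

\begin{lem}\label{alg}
Let $\Pi$ be a real polynomial of degree $m$ with $m-1$ distinct real critical points and distinct critical values. For any $c_0,\dots,c_{m-2}\in\R$, there is $\eta\in C_0^\infty(\R)$ such that
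$$
\int_\R\eta(\Pi(y))y^jdy=c_j\ \text{ for }0\leq j\leq m-2,\qquad\int_\R\eta'(\Pi(y))q(y)^2dy<0
$$
for every nonzero polynomial $q$ of degree at most $m-2$.
\end{lem}

\begin{proof}
Let $y_1,\dots,y_{m-1}$ be the critical points. On polynomials of degree at most $2m-2$, consider the functionals $L_\eta(q)=\int\eta'(\Pi)q\,dy$. Suppose that $L_\eta(q)=0$ for all $\eta\in C_0^\infty(\R)$. Then
$$
\sum_{\Pi(y)=s}\frac{q(y)}{|\Pi'(y)|}
$$
is constant over the regular values $s$. For $s$ near $\Pi(y_i)$, the roots away from $y_i$ contribute an analytic function of $s$, while the two roots near $y_i$ exist only on one side of $\Pi(y_i)$. The contribution of these two must therefore vanish. In a local coordinate $x$ with $\Pi=\Pi(y_i)\pm x^2$, this means that $q\,\frac{dy}{dx}$ is odd in $x$. In particular $q(y_i)=0$ for all $i$, so $q=\Pi'q_1$ with $\deg q_1\leq m-1$. As $q\,\frac{dy}{dx}=\pm2xq_1$, the function $q_1$ is even in $x$. Hence $q_1'(y_i)=0$ for all $i$, and $q_1$ is constant.

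By duality, every linear functional vanishing on $\Pi'$ is of the form $L_\eta$. Now
$$
\int\eta(\Pi)y^jdy=-\frac{L_\eta(y^{j+1}\Pi')}{j+1}.
$$
Choose a functional $L$ with $L(\Pi')=0$ and $L(y^{j+1}\Pi')=-(j+1)c_j$ for $j\leq m-2$. Then take $\eta$ such that $L_\eta(q)=L(q)-C\sum_iq(y_i)$, with $C$ large.
\end{proof}

\begin{lem}\label{pin}
Let $v$ be $C^m$ near $0$, with $\cP v=0$ for $t\neq0$ and $v=At^m+o(t^m)$, $A\neq0$. Let $J$ be a sufficiently small compact interval centered at $0$. For small $\e>0$ there are $f_\e\in C_0^\infty(\R)$ and $v_\e\in C^\infty(J)$ such that:
\begin{itemize}
\item[(a)] $\cP v_\e=e^{2mt}f_\e(v_\e)$ in $J$, and $v_\e\to v$ in $H^{m+1}(J)$ as $\e\to0$;
\item[(b)] $\|f_\e\|_{L^1}\to0$, and the supports of $f_\e$ and of $f_\e\circ v_\e$ shrink to $\{0\}$;
\item[(c)] for all $\psi\in H^m(J)$ with $\psi^{(m-1)}(0)=0$,
$$
-\int_Je^{2mt}f_\e'(v_\e)\psi^2dt\geq\frac c{\e^2}\sum_{i=0}^{m-2}|\psi^{(i)}(0)|^2-C\e\int_J|\psi^{(m)}|^2dt,
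$$
where $c,C>0$ are independent of $\e$.
\end{itemize}
\end{lem}

\begin{proof}
Let $v^\pm\in\ker\cP$ coincide with $v$ for $\pm t>0$. Let $\cK\in\ker\cP$ be such that $\cK\mathbf 1_{t>0}$ is a fundamental solution of $\cP$. It vanishes to order exactly $2m-1$ at $0$. Since $v^+-v^-=O(t^{m+1})$, there are numbers $\nu_j$ with
\begin{equation}\label{jump}
v^+-v^-=\sum_{j=0}^{m-2}\frac{(-1)^j}{j!}\nu_j\cK^{(j)}.
\end{equation}
Fix $\Pi$ as in Lemma \ref{alg}, with leading coefficient $A$. Let $\eta_*$ be given by that lemma for the moments $(0,\dots,0,\nu_{m-2})$, and let $\eta_0,\dots,\eta_{m-2}\in C_0^\infty(\R)$ satisfy $\int\eta_i(\Pi)y^j=\delta_{ij}$. Choose $R$ so large that the real zeros of $\Pi,\dots,\Pi^{(m-1)}$ lie in $(-R,R)$, and that $|s|<|\Pi(\pm R)|$ for every $s$ in the supports of these functions. We look for $f_\e$ in the form
$$
f_\e(s)=\e^{1-m}\eta(s/\e^m),\qquad\eta=\eta_*+\sum_{i=0}^{m-2}b_i\eta_i.
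$$

Let $v_\e^-\in\ker\cP$ have the same derivatives of order less than $2m$ at $0$ as $v^-(t)-At^m+\e^m\Pi(t/\e)$. Then $v_\e^-\to v^-$ smoothly. Define $v_\e=v_\e^-$ for $t\leq-R\e$, continue it as a solution of $\cP v_\e=e^{2mt}f_\e(v_\e)$ on $[-R\e,R\e]$, and as a solution of $\cP v_\e=0$ afterwards.

On $[-R,R]$, the function $U(y)=\e^{-m}v_\e(\e y)$ solves
$$
\e^{2m}P_0(-\e^{-1}\partial_y)U=\e\,e^{2m\e y}\eta(U).
$$
This equation and its Cauchy data depend smoothly on $(\e,b)$ near $(0,0)$, and $U=\Pi$ when $\e=0$. By the implicit function theorem, there is $b=b(\e)\to0$ such that
$$
\int_{-R}^Re^{2m\e y}\eta(U)y^jdy=\e^{m-2-j}\nu_j,\quad0\leq j\leq m-2.
$$
In other words, $\rho_\e=\cP v_\e$ satisfies $\int\rho_\e t^jdt=\nu_j$ for $j\leq m-2$. It is supported in $[-R\e,R\e]$, it is $O(\e^{1-m})$, and
$$
v_\e(t)=v_\e^-(t)+\int_{-\infty}^t\cK(t-s)\rho_\e(s)ds.
$$
For $t\geq R\e$, Taylor's formula and \eqref{jump} show that the integral is $v^+-v^-+O(\e)$, together with its derivatives. For $|t|\leq R\e$, its derivative of order $m+1$ is bounded, since $\cK^{(m+1)}(t)=O(t^{m-2})$. Hence $v_\e\to v$ in $H^{m+1}(J)$.

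In particular $v_\e^{(m)}$ has the sign of $A$ on $J$. At $\pm R\e$, the derivatives of $v_\e$ of order at most $m$ have the signs of those of $\Pi$ at $\pm R$. So $|v_\e|$ increases with $|t|$ outside $[-R\e,R\e]$, and $v_\e$ stays outside the support of $f_\e$ there. This proves (a) and (b).

For (c), write $\psi(\e y)=q(y)+O(\e^{m-1/2}\|\psi^{(m)}\|_{L^2(J)})$ on $[-R,R]$, where $q$ is the Taylor polynomial of degree $m-2$. By the choice of $\eta_*$, for small $\e$,
\begin{align*}
-\int_Je^{2mt}f_\e'(v_\e)\psi^2dt&=-\e^{2-2m}\int_{-R}^Re^{2m\e y}\eta'(U)\psi(\e y)^2dy\\
&\geq\e^{2-2m}\Big(c\sum_{i=0}^{m-2}\e^{2i}|\psi^{(i)}(0)|^2-C\e^{2m-1}\|\psi^{(m)}\|_{L^2(J)}^2\Big).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Take $\g=0$ for (i) and $\g=\frac{2m}{p-1}$ for (ii). Define $u_0$ by $u_0'=-e^{(1-d/2)t}W_0$, so that $u_0'(t+T)=e^{-\g T}u_0'(t)$ for $t\geq0$. If $\g>0$, we normalize $u_0(+\infty)=0$. If $\g=0$, we multiply $W_0$ by a constant, which changes neither $V_0$ nor $Q$; this constant is positive by Step 1 below. In this way, for $t\geq0$,
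\begin{equation}\label{self}
u_0(t+T)=e^{-\g T}u_0(t)\ \text{ if }\g>0,\qquad u_0(t+T)=u_0(t)-2mT\ \text{ if }\g=0.
\end{equation}

{\it Step 1: the values of $u_0$.} For even $j\geq0$, consider the blocks
$$
\Sigma_j=[t_j-\tfrac h4,\,t_{j+1}+\tfrac h4]\subset\Sigma_j'=[t_j-\tfrac h3,\,t_{j+1}+\tfrac h3].
$$
On $\Sigma_j'$ we have $\cP u_0=0$ except at the two nodes. Also $u_0'<0$ outside the closed short intervals. Up to a common factor and a relative error $o(1)$, the variation of $u_0$ on $I_j$ is $4^{-m}\int_0^1\omega$, while on each component of $\Sigma_j\setminus I_j$ it is at least $\int_0^{1/4}\omega>4^{-m}\int_0^1\omega$. So for small $h$, the values $u_0(t_j)$ and $u_0(t_{j+1})$ lie strictly between the values of $u_0$ at the ends of $\Sigma_j$. We fix such an $h$ for which Lemma \ref{model} holds.

\medskip
{\it Step 2: smoothing one block.} Apply Lemma \ref{pin}, after translations in $t$ and $u$, on small intervals $J_j$ and $J_{j+1}$ around $t_j$ and $t_{j+1}$. We get two local solutions, and two nonlinearities supported near the distinct values $u_0(t_j)$ and $u_0(t_{j+1})$.

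Continue both local solutions into $I_j$ as elements of $\ker\cP$. They converge smoothly to $u_0$ there, and we join them by a fixed cutoff in the middle third of $I_j$. Since $u_0'\neq0$ there, the result solves \eqref{ode} on $I_j\setminus(J_j\cup J_{j+1})$ with a third nonlinearity, which tends to $0$ smoothly. If $J_j$ and $J_{j+1}$ are small, its support avoids the values taken on them. Let $F_\e$ be the sum of the three nonlinearities. We now have a solution $u_\e$ of
\begin{equation}\label{block}
\cP u_\e=e^{2mt}F_\e(u_\e)
\end{equation}
on $J_j\cup I_j\cup J_{j+1}$. Moreover $\|F_\e\|_{L^1}\to0$, and $F_\e$ is supported in a fixed compact subset of the interior of $u_0(\Sigma_j)$.

Continue $u_\e$ in both directions as a solution of \eqref{block}. On the two remaining parts of $\Sigma_j'$ we have $|u_0'|\geq c>0$. As long as $|u_\e'|\geq c/2$, a change of variables gives
$$
\int|F_\e(u_\e)|dt\leq\frac2c\|F_\e\|_{L^1}\to0.
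$$
By variation of constants and a continuity argument, $u_\e$ exists on these parts and converges to $u_0$ in $C^{2m-1}$ there. In particular $F_\e(u_\e)=0$ on $\Sigma_j'\setminus\Sigma_j$, where the convergence is therefore smooth. We join $u_\e$ to $u_0$ by fixed cutoffs in the interior of $\Sigma_j'\setminus\Sigma_j$.

\medskip
{\it Step 3: the solution and the nonlinearity.} Carry out Step 2 for $j=0$ and $j=2$. Transport the result from $\Sigma_2'$ to $\Sigma_4',\Sigma_6',\dots$ by \eqref{self}, and keep $u_0$ elsewhere. Call the resulting smooth function $u$. It satisfies \eqref{self} for large $t$, and it is positive if $\g>0$. For $t<-2h$ it equals $c_0+c_1(1-r^2)^m$, so $u\in C^\infty(\R^N)$.

By Step 1, the intervals $u(\Sigma_j)$ are disjoint, and every other value of $u$ is taken at a single $t$, where $u'<0$. Thus \eqref{ode} defines a function $f$ on the range of $u$. It is smooth, because it vanishes near the ends of each $u(\Sigma_j)$. It is constant near $\max u$, and we extend it by this constant to larger values. For small $s>0$, respectively very negative $s$, \eqref{self} gives
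$$
f(e^{-\g T}s)=e^{-(\g+2m)T}f(s),\quad\text{respectively}\quad f(s-2mT)=e^{-2mT}f(s).
$$
So $f$ and $u$ have the required form, with $\chi$ of period $T$. In case (ii), setting $f=0$ on $(-\infty,0]$ makes $f$ a $C^1$ function on $\R$.

\medskip
{\it Step 4: stability.} Let $W$ and $V$ be as in \eqref{jac}. Now $o(1)$ refers to $\e\to0$, and it is uniform in $j$ by periodicity. Outside the blocks $\Sigma_j'$ we have $V=V_0$, and inside them $V_0=0$.

Let $I$ be a component of $\Sigma_j'\setminus(J_j\cup J_{j+1})$. On $I$, the function $1/u'$ is bounded in $C^1$, while $f(u)$ tends to $0$ in $L^1$ and vanishes at the ends. Hence
$$
\int_IV\phi^2dt=-\int_If(u)\Big(\frac{e^{2mt}\phi^2}{u'}\Big)'dt=o(1)\|\phi\|_{H^m(I)}^2.
$$
On the interval $J_j$ around any node, put $\beta=\phi^{(m-1)}(t_j)/W^{(m-1)}(t_j)$ and $\psi=\phi-\beta W$. Then $\psi^{(m-1)}(t_j)=0$, and by \eqref{jac},
$$
V\phi^2=V\psi^2+(2\beta\phi-\beta^2W)\cL_1W.
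$$
We have $W\to W_0$ in $H^m(J_j)$. So $\cL_1W\to\mu_j$ in $H^{-m}$, with supports shrinking to $t_j$, and $\psi^{(i)}(t_j)=\phi^{(i)}(t_j)+o(1)\|\phi\|_{H^m(J_j)}$ for $i\leq m-2$. Once $c\e^{-2}\geq K$, Lemma \ref{pin}(c) gives
$$
-\int_{J_j}V\phi^2dt\geq K\sum_{i=0}^{m-2}|\phi^{(i)}(t_j)|^2-\big\langle\mu_j,2\beta_j\phi-\beta_j^2W_0\big\rangle-o(1)\|\phi\|_{H^m(J_j)}^2.
$$
Summing these estimates and using Lemma \ref{model}, we arrive at
$$
\cE_0(\phi;\R)-\int_\R V\phi^2dt\geq(c-o(1))\|\phi\|_{H^m(\R)}^2.
$$
For small $\e$, \eqref{goal} holds and $u$ is stable in $\R^N$.
\end{proof}

\begin{cor}\label{sharp}
Let $m\geq3$ and $N\geq2m+5$.
\begin{itemize}
\item[(i)] Theorem \ref{thm1}{\rm(i)} and Corollary \ref{liou}{\rm(i)} fail for every $0\leq\g<\g_*$, and both bounds of Theorem \ref{thm1}{\rm(ii)} fail.
\item[(ii)] The conclusion of Theorem \ref{thm2} fails for some $\Phi(s)=O(e^s)$, and for some $\Phi(s)=O(s^p)$ whenever $p>p_*$.
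\item[(iii)] Each equation of Theorem \ref{thm3} has, for a suitable smooth periodic $g$, an unbounded stable weak solution in $H^m_{\rm loc}(\R^N)$, smooth outside the origin.
\end{itemize}
\end{cor}

\begin{proof}
Let $u$ be the solution constructed above for some $\g\in[0,\g_*)$. Set $u_k(x)=e^{k\g T}u(e^{kT}x)$ if $\g>0$, and $u_k(x)=u(e^{kT}x)+2mkT$ if $\g=0$. These are smooth stable solutions for nonlinearities $f_k$ obtained by translating $g$, so they admit a common $\Phi$. Uniformly in $k$,
$$
|\nabla^iu_k|\leq C|x|^{-\g-i}\ \text{ for }1\leq i\leq2m,\qquad|f_k'(u_k)|\leq C|x|^{-2m}.
$$
Outside $B_{Ce^{-kT}}$, $u_k$ coincides with $u_\infty=|x|^{-\g}\chi(\ln|x|)$, respectively $u_\infty=-2m\ln|x|+\chi(\ln|x|)$. Since $\g<\frac d2$, we have $u_k\to u_\infty$ in $H^m_{\rm loc}$. By dominated convergence, $u_\infty$ is a stable weak solution for the periodic extension of $g$. All the assertions follow, because $\Theta(0,r)$ is comparable to $r^{-2\g}$ for $u_\infty$, and also for $u$ when $r$ is large.
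\end{proof}

\begin{rem}\label{JL}
Consider the explicit singular solution for $u^p$, with $\g=\frac{2m}{p-1}<\frac d2$, or for $e^u$, with $\g=0$. Let $\tau=\frac d2-1-\g$ and $a_j=\frac d2+2j$. By \eqref{P} and \eqref{planch}, it is stable if and only if
$$
\prod_{j=0}^{m-1}\big[(a_j+1)^2-\tau^2\big]\leq\prod_{j=0}^{m-1}a_j^2.
$$
This forces $\tau^2\geq1+d$, whereas Theorem \ref{thm3} only needs $\tau^2>1+\frac d{2m-1}$. Hence $p_*$ is strictly below the Joseph--Lundgren exponent, and the singular solution for $e^u$ is unstable in dimension $2m+5$. The two conditions come from $\xi=0$ and $\xi\to\infty$ in the symbol $S_0$. They coincide when $m=1$, which explains why the two models give the sharp thresholds for second order equations.
\end{rem}

\end{document}
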